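# Global existence and blow-up for compressible nonlinear elastic waves in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which homogeneous isotropic hyperelastic materials in the plane have global smooth solutions for all small, smooth, compactly supported data. Three conditions on the stored energy are necessary and sufficient. The condition on shear waves differs from the one proposed previously, which we show to be insufficient. Under the quadratic null condition alone we prove the lifespan bound $\liminf\varepsilon^2\log T_\varepsilon\ge 1/H$ with an explicit constant $H$, and we show that it is attained for rotationally symmetric data. The existence results also cover variational systems of two wave equations with different speeds and arbitrary quadratic coupling.

## 1. Introduction

### 1.1 The problem

We study
$$\partial_t^2u=\operatorname{div}W'(\nabla u),\qquad (u,\partial_tu)|_{t=0}=\varepsilon(f,g),\tag{1.1}$$
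where $u(t,x)\in\mathbb R^2$, $x\in\mathbb R^2$, and $f,g$ are smooth and supported in $|x|\le r_0$. The function $W$ is smooth near $0\in\mathbb R^{2\times2}$, and $W=W_2+O(|G|^3)$ with
$$W_2(G)=\tfrac12c_1^2|G|^2+\tfrac12(c_2^2-c_1^2)|DG|^2,\qquad 0<c_1<c_2 .$$
Write $x=r\omega$ with $\omega=(\cos\theta,\sin\theta)$, let $J$ be the rotation by $\pi/2$, and put $\omega^\perp=J\omega$. We treat two cases.

* **(E) Elasticity.** Here $DG=\operatorname{tr}G$. The polarizations are $e_1=\omega^\perp$ (shear) and $e_2=\omega$ (pressure).
* **(S) Two scalar waves.** Here $DG$ is the second row of $G$, and $e_1,e_2$ is the standard basis.

We call $W$ *isotropic* if we are in case (E) and $W(OGO^T)=W(G)$ for all $O\in O(2)$. Up to null Lagrangians, this includes every homogeneous isotropic hyperelastic material with shear speed $c_1$ and pressure speed $c_2>c_1$.

Fix a neighbourhood of $0$ on which $W$ satisfies the strict Legendre–Hadamard condition. Let $T_\varepsilon$ be the lifespan of the smooth solution with $\nabla u$ in this neighbourhood. We use the following standard local theory [HKM, J3]. The solution is unique and supported in $r\le c_2t+r_0$. It continues as long as $\nabla u$ stays small and the second derivatives of $u$ stay bounded. On each bounded time interval, $u/\varepsilon$ converges with all derivatives, as $\varepsilon\to0$, to the solution $u^{\rm lin}$ of the linearized equation with data $(f,g)$.

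Throughout, $j\in\{1,2\}$, $i=3-j$ and $E_j=e_j\otimes\omega$. Define
$$\alpha_j=W'''(0)[E_j,E_j,E_j],\quad \beta_j=W'''(0)[E_j,E_j,E_i],\quad \gamma_j=W''''(0)[E_j,E_j,E_j,E_j],$$
$$\kappa_j=\gamma_j-\frac{3\beta_j^2}{c_i^2-c_j^2},\qquad b_j=\frac{\kappa_j}{4c_j^2}.$$
These are functions of $\theta$. For isotropic $W$ they are constants, and $\alpha_1=\beta_2=0$ by reflection symmetry.

### 1.2 Previous results

In three dimensions, Agemi [Ag] and Sideris [S] proved small-data global existence for isotropic elasticity under the null condition $\alpha_2=0$. John [J2] proved blow-up when it fails.

In two dimensions waves decay only like $t^{-1/2}$, so cubic terms matter too. Alinhac [Al] settled the scalar wave equation. Lei [L] and Wang [W] proved global existence for incompressible Hookean elasticity, which has only one speed.

For several speeds, Hoshiga proved global existence [H1] and a lifespan bound $\liminf\varepsilon^2\log T_\varepsilon\ge1/H$ [H2]. In [H2] the only quadratic terms allowed in the equation for $u^k$ are $\partial u^k\partial^2u^k$ and $\partial u^l\partial u^l$, and each must be a null form for its own speed. Both papers exclude quadratic quasilinear coupling between different speeds, which is present in elasticity.

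For compressible elasticity in the plane, Zha [Z1] proposed the null conditions
$$\alpha_2=\gamma_1=\gamma_2=0.\tag{1.2}$$
He proved global existence under (1.2) for radial displacements, which contain no shear waves, and left general data open. The two-dimensional problem is also listed as open in [L] and in [Z2], where further partial results are cited. I know of no later solution.

### 1.3 New results

**Theorem 1.** *Let $W$ be isotropic. The following are equivalent.*

1. *For all $f,g\in C_c^\infty(\mathbb R^2;\mathbb R^2)$, one has $T_\varepsilon=\infty$ for all sufficiently small $\varepsilon>0$.*
2. *$\alpha_2=\kappa_1=\kappa_2=0$.*

To make this explicit, write the stored energy as $\Phi(d,v)$, where $d=\frac12(\lambda_1-\lambda_2)^2$, $v=\lambda_1\lambda_2-1$, and $\lambda_1,\lambda_2$ are the principal stretches. At $G=pE_2+qE_1$ we have $d=\frac12(p^2+q^2)$ and $v=p$. Thus $c_2^2-c_1^2=\Phi_{vv}(0,0)$, and condition 2 says that, at $(0,0)$,
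$$\Phi_{vvv}+3\Phi_{dv}=0,\qquad \Phi_{dd}\Phi_{vv}=\Phi_{dv}^2,\qquad \Phi_{vvvv}+6\Phi_{dvv}+3\Phi_{dd}=0 .$$
In particular, (1.2) gives small-data global existence if and only if $\Phi_{dv}=0$ as well. For example, $\Phi=d+\frac12v^2+dv-\frac12v^3$ satisfies (1.2) and has arbitrarily small solutions that break down.

The correction to $\gamma_1$ comes from the pressure disturbance that a shear wave carries with it. It is familiar from the theory of plane quasi-transverse waves [KuS].

For the quantitative statement, let
$$F_j(\rho,\theta)=\lim_{t\to\infty}\big(r^{1/2}e_j\cdot\partial_ru^{\rm lin}\big)\big|_{r=c_jt+\rho},\qquad H=\max_{j,\rho,\theta}\big\{-b_j\,\partial_\rho(F_j^2)\big\}\ge0 .$$
These radiation fields are constructed in Section 6.1.

**Theorem 2.** *In case (E) or (S), assume $\alpha_1\equiv\alpha_2\equiv0$.*

*(a) If $\kappa_1\equiv\kappa_2\equiv0$, then $T_\varepsilon=\infty$ for small $\varepsilon$, and*
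$$|\partial u|\le C\varepsilon\langle t\rangle^{-1/2}\sum_j\langle r-c_jt\rangle^{-3/5}.$$

*(b) In general, $\liminf_{\varepsilon\to0}\varepsilon^2\log T_\varepsilon\ge1/H$.*

*(c) If $W$ is isotropic, $f$ and $g$ commute with rotations, and $H>0$, then $\lim_{\varepsilon\to0}\varepsilon^2\log T_\varepsilon=1/H$.*

Parts (a) and (b) require no symmetry of the data. The data in (c) may carry both shear and pressure waves. We do not prove the upper bound for nonsymmetric data. Unlike [H1, H2], we treat only two speeds and variational equations.

### 1.4 Method

Alinhac's ghost weight controls the favourable components of a wave near the fast cone. Near the slow cone its flux has no sign, and there we use the dilation multiplier $t\partial_t+r\partial_r+\frac12$ instead. The resulting energy loses no derivatives, but it may grow like $t^K$. The point is that $K$ does not depend on the number of derivatives. A second estimate gains a factor $t^{-1/4}$ for every two derivatives given up, and iterating it removes the growth.

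We also use the idea of Klainerman and Sideris [KS] of eliminating $\partial_t$ with the scaling field, asymptotic equations along characteristics as in [Hö, H2], and John's wave decomposition [J1]. The descent in the number of derivatives and the use of the Jacobian of the characteristic flow have analogues in Christodoulou's work on shocks [C].

## 2. Notation and the main a priori estimate

Until Section 7.2 we assume $\alpha_1\equiv\alpha_2\equiv0$. We work for $t\ge1$ on the support of $u$, where $r\lesssim t$. Put
$$\nu=\tfrac35,\quad \sigma=\tfrac1{100},\quad \eta=\varepsilon^{1/2},\quad \rho_j=r-c_jt,\quad L_j=\partial_t+c_j\partial_r,\quad S=t\partial_t+r\partial_r .$$
We write $\partial=(\partial_t,\nabla)$ and $v^j=e_j\cdot v$, and $\|\cdot\|$ is the norm of $L^2(\mathbb R^2)$. The *good components* of $v$ for the speed $c_j$ are
$$\mathcal G_jv=(c_j\nabla v+v_t\otimes\omega,\ e_i\cdot v_t),\qquad |\mathcal G_jv|\approx|L_jv|+r^{-1}|\partial_\theta v|+|\partial_rv^i| .$$
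With $\bar c=(c_1+c_2)/2$, let
$$\mathcal Z_1=\{r\le\bar ct\},\qquad \mathcal Z_2=\{r\ge\bar ct\},\qquad \mathcal X=\{r\ge c_1t/2\}.$$
In $\mathcal Z_j$ we abbreviate $\rho=\rho_j$ and $\mathcal G=\mathcal G_j$.

Let $J_0=J$ in case (E) and $J_0=0$ in case (S). Let $\Gamma^a$ denote a product of $|a|$ operators from
$$\partial_t,\quad\partial_1,\quad\partial_2,\quad\partial_\theta-J_0,\quad S-1 .$$
Put $u_a=\Gamma^au$ and $|u|_k=\sum_{|a|\le k}|u_a|$. Similarly $|\partial u|_k=\sum_{|a|\le k}|\partial u_a|$, $|\mathcal Gu|_k=\sum_{|a|\le k}|\mathcal Gu_a|$, and so on.

In $\mathcal X$ we also use $[w]_k=\sum_{|b|\le k}|Z^bw|$, where $Z\in\{\partial_t,\partial_r,\partial_\theta,S\}$. There $[u]_k\approx|u|_k$ and $[\partial u]_k\approx|\partial u|_k$, whether components are taken in the Cartesian or the polar frame.

Fix cutoffs $\chi_1\in C_c^\infty(c_1/2,\bar c)$ and $\chi_2\in C_c^\infty(\bar c,\infty)$, with $0\le\chi_j\le1$ and $\chi_j=1$ near $c_j$. They are always evaluated at $r/t$. Define
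$$V_j=-\frac{\chi_j}{2c_j}(\partial_t-c_j\partial_r)(r^{1/2}u^j),$$
extended by zero to all $r\in\mathbb R$, and
$$A_k(t)=\sup_x\big(t^{1/2}\langle\rho\rangle^\nu|\partial u|_k+t|\mathcal Gu|_k\big),\qquad B_k(t)=\varepsilon+\max_j\sup_x\langle\rho_j\rangle^\nu[V_j]_k .$$

**Proposition 3.** *There are an integer $n\ge2$ and constants $\delta,C>0$ with the following property. Let $M\ge1$, and let $\varepsilon$ be small depending on $M$. Suppose that on $[1,T]$, where $T<T_\varepsilon$,*
$$A_0\le\eta,\qquad A_n\le\eta t^\delta,\qquad \int_1^t\Big(A_1+\frac{A_1^2}{M}\Big)\frac{d\tau}\tau\le1+\delta\log t.\tag{H}$$
*Then on $[1,T]$, for $k\le n$,*
$$L_jV_j+\frac{b_j}tV_j^2\partial_rV_j=\mathcal R_j,\qquad[\mathcal R_j]_n\le C\varepsilon t^{-21/20}\langle\rho_j\rangle^{-\nu},\tag{2.1}$$
$$t^{1/2}|\partial u|_k\le C[V_j]_k+C\varepsilon t^{-1/20}\langle\rho_j\rangle^{-\nu}\quad\text{in }\mathcal Z_j,\tag{2.2}$$
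$$A_k\le CB_k(1+B_{\lfloor k/2\rfloor}).\tag{2.3}$$

Hypothesis (H) allows second derivatives to grow. This flexibility, and the parameter $M$, will let us follow the solution almost up to its blow-up time.

Sections 3–5 prove Proposition 3, and (H) is assumed there. Put $N=2n-1$. The parameters are chosen in the order $n,\delta,M,\varepsilon$. Implicit constants never depend on $M,\varepsilon,T$, and $C$ does not depend on $\delta$ in expressions $C\delta$. The constants $K,K_1,K_2$ depend only on $c_1,c_2$.

## 3. The top-order energy

### 3.1 Commutation

Let $Q=W'(\nabla u)-W_2'(\nabla u)$ and $h=W''(\nabla u)-W''(0)$. Define $\hat\Gamma$ on matrix fields by $\hat\Gamma=\partial$, $\partial_\theta+\mathsf J$ or $S$, according as $\Gamma=\partial$, $\partial_\theta-J_0$ or $S-1$. Here $\mathsf JG=GJ-J_0G$. Then $\nabla\Gamma v=\hat\Gamma\nabla v$. The map $\mathsf J$ is skew and commutes with $W_2'$, and so
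$$\partial_t^2u_a=\operatorname{div}\big(W_2'(\nabla u_a)+Q_a\big),\qquad Q_a=\hat\Gamma^aQ.\tag{3.1}$$

Call a constant trilinear form $\mathcal N$ *null* if $\mathcal N(E_j,E_j,E_j)=0$ for both $j$ and all $\theta$. By assumption, $W'''(0)$ is null. Commuting $\partial_\theta+\mathsf J$ through $\mathcal N$ produces the form
$$-\mathcal N(\mathsf J\cdot,\cdot,\cdot)-\mathcal N(\cdot,\mathsf J\cdot,\cdot)-\mathcal N(\cdot,\cdot,\mathsf J\cdot).$$
This is again null, because $\mathsf JE_j=-\partial_\theta E_j$.

Hence $Q_a$ is a sum of *products* of two kinds. The first kind is $\mathcal N(\nabla u_b,\nabla u_c,\cdot)$ with $\mathcal N$ null. The second kind is multilinear in at least three factors $\nabla u_b$, with coefficients that are smooth functions of $\nabla u$. The orders $|b|$ of the factors add up to at most $|a|$. Since $|\partial u|_n\le\eta$,
$$|Q|_k:=\sum_{|a|\le k}|Q_a|\lesssim|\nabla u|_{\lfloor k/2\rfloor}|\nabla u|_k,\qquad k\le N.\tag{3.2}$$

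We can write $Q_a=h\nabla u_a+R_a$, where $R_a$ is a sum of products whose factors all have order less than $\max(|a|,1)$. For $Z\in\{\partial_t,S\}$ put
$$\Theta_a=\big(\tfrac12h\nabla u_a+R_a\big):\nabla u_a,\qquad \Theta_a^Z=\big(\tfrac12(Zh)\nabla u_a+ZR_a\big):\nabla u_a .$$
Since $h$ is symmetric,
$$Q_a:Z\nabla u_a=Z\Theta_a-\Theta_a^Z.\tag{3.3}$$

Fix $1\le k\le N$. With sums over $|a|\le k$, define
$$\varpi_a=t^{-4\delta\max(|a|,1)},\qquad X^2=t^{-1}\sum\varpi_a|\partial u_a|^2,\qquad Y^2=\langle\rho\rangle^{-2\nu}\sum\varpi_a|\mathcal Gu_a|^2 .$$

**Lemma 4.** *Pointwise,*
$$\sum\varpi_a\Big(|\Theta_a|+|Q_a:\nabla u_a|+|Q_a:(\partial_tu_a\otimes\omega)|+|Q_a|^2\Big)\lesssim\eta X(X+Y),$$
$$\sum\varpi_a|\Theta_a^Z|\lesssim(\eta+A_1)X(X+Y).$$

*Proof.* In $\mathcal Z_j$ put $G^\flat=G-(G:E_j)E_j$. Both $(\nabla v)^\flat$ and $(v_t\otimes\omega)^\flat$ are $O(|\mathcal Gv|)$. A null form satisfies
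$$|\mathcal N(G_1,G_2,G_3)|\lesssim|G_1^\flat||G_2||G_3|+|G_1||G_2^\flat||G_3|+|G_1||G_2||G_3^\flat| .$$

Let $l=\max(|a|,1)$. In every product that occurs, each factor has order at most $l$. The total order is at most $l$ in the first estimate and at most $l+1$ in the second. Let $\nabla u_c$ be a factor of highest order. The other factors have order at most $n$.

Put $x_c=t^{-1/2}|\partial u_c|$ and $y_c=\langle\rho\rangle^{-\nu}|\mathcal Gu_c|$. The product is $O(\mathsf c\,x_c)$, and its pairing with $\nabla u_a$ or $\partial_tu_a\otimes\omega$ is
$$O\big(\mathsf c\,(x_cx_a+y_cx_a+x_cy_a)\big).$$
Here $\mathsf c=A_{l'}$ for the first kind and $\mathsf c=A_{l'}A_{l''}$ for the second, where $l',l''$ are the next highest orders.

If $\max(|c|,1)=l$, the other factors have total order $0$ in the first estimate and at most $1$ in the second. Then $\mathsf c\le\eta$ or $\mathsf c\le A_1$ respectively, and $\varpi_a=\varpi_c$. Otherwise $\mathsf c\le\eta t^{2\delta}$ and $\varpi_a^{1/2}\le t^{-2\delta}\varpi_c^{1/2}$. Summing proves the lemma. ∎

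### 3.2 Polynomial growth with a fixed exponent

**Proposition 5.** *There is an integer $K\ge1$, depending only on $c_1,c_2$, such that $\||\partial u|_N\|\lesssim\varepsilon t^K$ if $\delta$ is small.*

*Proof.* **Identities.** Write $v=u_a$ and drop the index $a$ from $Q_a$ and $\Theta_a$. Put $\Sigma=W_2'(\nabla v)$ and
$$\mathfrak e=\tfrac12|v_t|^2+W_2(\nabla v),\qquad \mathfrak l=\tfrac12|v_t|^2-W_2(\nabla v),\qquad \mathfrak d=t\mathfrak e+rv_t\cdot v_r+\tfrac12v\cdot v_t .$$
Multiply (3.1) by $v_t$ and by $(S+\frac12)v$. Using (3.3) and $(S+3)w=\partial_t(tw)+\operatorname{div}(xw)$, we get
$$\partial_t(\mathfrak e+\Theta)=\operatorname{div}\big((\Sigma+Q)^Tv_t\big)+\Theta^{\partial_t},\tag{3.4}$$
$$\partial_t(\mathfrak d+t\Theta)=\operatorname{div}\big((\Sigma+Q)^T(S+\tfrac12)v+x(\mathfrak l-\Theta)\big)+3\Theta+\Theta^S-\tfrac32Q:\nabla v.\tag{3.5}$$

Let $\mathfrak f_j=c_j\mathfrak e+v_t\cdot\Sigma\omega$. Since $|D(v_t\otimes\omega)|=|e_2\cdot v_t|$, expanding the squares gives
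$$c_j\mathfrak f_j=W_2(c_j\nabla v+v_t\otimes\omega)+\tfrac12(c_j^2-c_i^2)(e_i\cdot v_t)^2,$$
$$\mathfrak e+c_1v_t\cdot v_r=\tfrac12|c_1\nabla v+v_t\otimes\omega|^2+\tfrac12(c_2^2-c_1^2)|D\nabla v|^2 .$$
Therefore
$$\mathfrak f_2\approx|\mathcal G_2v|^2,\qquad|\mathfrak f_1|\lesssim|\mathcal G_1v|^2,\qquad \mathfrak e+c_1v_t\cdot v_r\approx|\mathcal G_1v|^2.\tag{3.6}$$

**The norm.** Let
$$q=\exp\Big(M\int_{-\infty}^{\rho_2}\langle s\rangle^{-2\nu}ds\Big),\qquad p=\langle\rho_1\rangle q,\qquad\chi=\chi_1 .$$
Choose $t_0=t_0(M)\ge\sup q$ so that $q\le2$ in $\mathcal Z_1$ for $t\ge t_0$. On $[1,t_0]$ we have $\||\partial u|_N\|\lesssim\varepsilon$ for small $\varepsilon$, by convergence to $u^{\rm lin}$ and conservation of the linear energies. From now on $t\ge t_0$. Define
$$\mathcal E[v]=\int p|\partial v|^2+t\chi|\mathcal G_1v|^2+t^{-1}|v|^2,\qquad\mathbf E=\sum_{|a|\le N}\varpi_a\mathcal E[u_a].$$
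Then $\mathbf E(t_0)\lesssim\varepsilon^2t_0^2$.

Where $\chi\ne1$ we have $\langle\rho_1\rangle\gtrsim t$. Moreover,
$$\int\chi\,v\cdot v_t=\int\chi\,v\cdot L_1v+\frac{c_1}2\int|v|^2\operatorname{div}(\chi\omega),\qquad \operatorname{div}(\chi\omega)=O(t^{-1}).\tag{3.7}$$
Consequently, with constants depending only on $c_1,c_2$,
$$t\int q|\mathcal G_1v|^2+\Big|\int v\cdot v_t\Big|\lesssim\mathcal E[v].\tag{3.8}$$
Take $k=N$ in Lemma 4. Since $2\nu\ge1$,
$$\int pX^2+\int_{\mathcal Z_1}pY^2\lesssim\frac{\mathbf E}t,\qquad Y\lesssim t^{1/2}X.\tag{3.9}$$

**The energy.** Set
$$\mathbf F=\sum_{|a|\le N}\varpi_a\int K_1p(\mathfrak e+\Theta)+\chi(\mathfrak d+t\Theta)+K_1t^{-1}|v|^2 .$$
We have
$$\mathfrak d=t(\mathfrak e+c_1v_t\cdot v_r)+\rho_1v_t\cdot v_r+\tfrac12v\cdot v_t .$$
By (3.6) and (3.7), for large $K_1$ the terms without $\Theta$ in each integral add up to a quantity comparable to $\mathcal E[v]$. By Lemma 4 and (3.9), the terms with $\Theta$ contribute $O(\eta\mathbf E)$ in total. So for small $\varepsilon$ we have $\mathbf F\approx\mathbf E$, with constants depending only on $c_1,c_2$.

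Now differentiate $\mathbf F$, using (3.4) and (3.5). The terms quadratic in $v$ are of three types.

* Derivatives of $p$ give $K_1$ times
$$-\int q\frac{\rho_1}{\langle\rho_1\rangle}\mathfrak f_1-M\int p\langle\rho_2\rangle^{-2\nu}\mathfrak f_2 .$$
The first term is $O(\mathcal E[v]/t)$ by (3.6) and (3.8). The second has a favourable sign.
* Derivatives of $\chi$ give an integrand $O(|\partial v|^2+t^{-2}|v|^2)$, supported where $p\gtrsim t$. Its integral is $O(\mathcal E[v]/t)$.
* The derivative of $t^{-1}\|v\|^2$ is $O(\mathcal E[v]/t)$ by (3.8).

The constants in these three estimates depend only on $c_1,c_2$. Derivatives of $\varpi_a$ contribute at most $C\delta\mathbf E/t$. The remaining terms are covered by Lemma 4, because $p\ge1$ and $|\partial p|\lesssim Mp$. (In the terms containing both $\partial\chi$ and $Q$, first apply Cauchy's inequality.) With $A=M\eta+A_1$ we obtain
$$\mathbf F'+\frac M{K_2}\int_{\mathcal Z_2}pY^2\le(K_2+C\delta)\frac{\mathbf F}t+CA\int pX(X+Y).$$
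Use (3.9), and absorb the part containing $Y$ over $\mathcal Z_2$ into the left side. This gives
$$\mathbf F'\le\Big(K_2+C\delta+CA+\frac{CA^2}M\Big)\frac{\mathbf F}t .$$
If $\delta$ and $M\eta$ are small, (H) and Gronwall's inequality yield $\mathbf F\lesssim\varepsilon^2t_0^2t^{K_2+1}\le\varepsilon^2t^{K_2+3}$. We may assume $\varpi_a\ge t^{-1}$, so any integer $K\ge(K_2+4)/2$ works. ∎

## 4. Removing the growth

In polar components, equation (3.1) for $v=u_a$ reads
$$\big(\partial_t^2-c_j^2\partial_r^2-c_j^2r^{-1}\partial_r\big)v^j=\partial_r(Q_a:E_j)+c_0r^{-1}\partial_\theta\partial_rv^i+\mathsf r.\tag{4.1}$$
Here $c_0=c_2^2-c_1^2$ in case (E) and $c_0=0$ in case (S). The symbol $\mathsf r$ denotes a linear combination, with coefficients smooth in $\theta$, of the components of $r^{-2}\partial_\theta^lv$ for $l\le2$ and of $r^{-1}\partial_\theta Q_a$. In case (E), (4.1) follows from $\operatorname{div}v=\partial_rv^2+r^{-1}(v^2+\partial_\theta v^1)$.

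Define
$$\zeta_a^j=\Big(c_j^2-\frac{r^2}{t^2}\Big)\partial_ru_a^j+Q_a:E_j,$$
$$\Pi_k(t,\theta)=\frac1t\sup_{r\ge c_1t/2}|u|_{k+2}+\frac1t\int_{c_1t/2}^\infty|Q|_{k+1}\,dr .$$

**Lemma 6.** *In $\mathcal X$, for $j=1,2$,*
$$[\zeta_a^j]_k\lesssim\Pi_{|a|+k},\qquad|\mathcal Gu_a|\lesssim|Q_a|+\Pi_{|a|}.$$

*Proof.* Insert the identity
$$t^2\partial_t^2=\partial_r(r^2\partial_r-2rS)+S^2+S\tag{4.2}$$
into (4.1). The result is
$$\partial_r\Big(\zeta_a^j+\frac{2r}{t^2}Sv^j+\frac{c_j^2v^j+c_0\partial_\theta v^i}r\Big)=t^{-2}(S^2+S)v^j+\mathsf r .$$
Integrate from $r$ to the edge of the support, a distance $O(t)$. The fields $\partial_t,\partial_r,\partial_\theta$ commute with $\int_r^\infty$, and $S\int_r^\infty=\int_r^\infty(S+1)$. This proves the first estimate.

In $\mathcal X\cap\mathcal Z_j$ we have $|c_i^2-r^2/t^2|\gtrsim1$ and $|c_j^2-r^2/t^2|\approx|\rho_j|/t$. Hence
$$|\partial_rv^i|+t^{-1}|\rho_j||\partial_rv^j|\lesssim|Q_a|+\Pi_{|a|}.$$
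The second estimate follows, since $L_j=t^{-1}(S-\rho_j\partial_r)$ and $r^{-1}|\partial_\theta v|\lesssim\Pi_{|a|}$. ∎

We now fix $n=8K+5$, so that $N-8K=n+4$.

**Proposition 7.** *If $\delta$ is small, then*
$$\||\partial u|_{n+4}\|+t^{-1/2}\||u|_{n+4}\|\lesssim\varepsilon t^\sigma,\qquad\Pi_{n+1}\lesssim\ell:=\varepsilon t^{-5/4+\sigma}.\tag{4.3}$$

*Proof.* Suppose that $\||\partial u|_{k+2}\|\lesssim\varepsilon t^\lambda$, where $\lambda\ge0$ and $1\le k\le N-2$. By (3.2) and (H),
$$\||Q|_{k+2}\|\lesssim\varepsilon t^{\lambda-1/2+\delta}.$$
Apply Duhamel's formula to (3.1), starting from time $1$. The symbol of the sine propagator is $O(\min(t,|\xi|^{-1}))$, hence $O(t^{1/2}|\xi|^{-1/2})$. So the free part of $u_a$ is $O(\varepsilon t^{1/2})$ in $L^2$. The source is a divergence, so it contributes $O(\int_1^t\|Q_a\|\,d\tau)$. Thus
$$\||u|_{k+2}\|\lesssim\varepsilon t^{\lambda+1/2+\delta}.\tag{4.4}$$
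On each ray,
$$\sup_{r\ge c_1t/2}|w|^2\lesssim t^{-1}\int|w||w_r|\,r\,dr.\tag{4.5}$$
Combining this with Cauchy–Schwarz for the integral in $\Pi_k$ gives
$$\|\Pi_k\|_{L^2_\theta}\lesssim\varepsilon t^{\lambda-5/4+\delta}.\tag{4.6}$$

Now use $X$ and $Y$ at order $k$. Outside $\mathcal X$ we have $Y\lesssim X$. Inside $\mathcal X$, Lemma 6 and the bound on $|Q_a|^2$ in Lemma 4 give $Y\lesssim X+\langle\rho\rangle^{-\nu}\Pi_k$. Since $2\nu>1$,
$$\int Y^2\lesssim\int X^2+t\|\Pi_k\|_{L^2_\theta}^2 .$$
The energy $\mathbf e=\sum_{|a|\le k}\varpi_a\int(\mathfrak e+\Theta_a)$ is comparable to $t\int X^2$. By (3.4), Lemma 4, (4.6) and $A_1\le t^\delta$,
$$\mathbf e'\le C(\delta+\eta+A_1)\frac{\mathbf e}t+C'\varepsilon^2t^{2\lambda-3/2+3\delta}.$$
Gronwall's inequality and (H) give
$$\||\partial u|_k\|\lesssim\varepsilon t^{\max(\lambda-1/4,\,0)+C\delta}.$$

Start from Proposition 5 and apply this step $4K$ times. We obtain $\||\partial u|_{n+4}\|\lesssim\varepsilon t^{C\delta}$. Then use (4.4) and (4.6) with $k=n+2$. The Sobolev inequality on the circle gives $\Pi_{n+1}\lesssim\|\Pi_{n+2}\|_{L^1_\theta}$, and (4.3) follows for small $\delta$. ∎

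## 5. Pointwise estimates and the profile equation

### 5.1 The interior

By (4.2), $v=u_a$ satisfies
$$\operatorname{div}W_2'(\nabla v)-t^{-2}(r^2\partial_r^2+2r\partial_r)v=t^{-2}(S^2v-Sv-2x\cdot\nabla Sv)-\operatorname{div}Q_a .$$
In the variable $y=x/t$, the left side is $t^{-2}$ times a fixed operator with smooth coefficients, strongly elliptic for $|y|<c_1$. Let $\mathcal B'\Subset\mathcal B\Subset\{|y|<c_1\}$ be fixed discs in $y$. The interior elliptic estimates, written in the variable $x$, are
$$\|\nabla v\|_{L^2(\mathcal B')}\lesssim t^{-1}\||v|_2\|+\|Q_a\|_{L^2(\mathcal B)},$$
$$\|\nabla^2v\|_{L^2(\mathcal B')}\lesssim t^{-2}\||v|_2\|+t^{-1}\|\nabla Sv\|_{L^2(\mathcal B)}+\|\nabla Q_a\|_{L^2(\mathcal B)} .$$
In $\mathcal B$, (H) and (3.2) give $|Q|_k\lesssim t^{-1}|\nabla u|_k$. So (4.3) yields, in turn,
$$\||\nabla u|_{n+2}\|_{L^2(r\le3c_1t/4)}\lesssim\varepsilon t^{-1/2+\sigma},\qquad\||\nabla^2u|_{n+1}\|_{L^2(r\le c_1t/2)}\lesssim\varepsilon t^{-3/2+\sigma}.$$

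On the disc $r\le c_1t/2$, the scaled Sobolev inequalities give $|u|_{n+1}\lesssim\varepsilon t^{-1/2+\sigma}$ and $\||\nabla u|_{n+1}\|_{L^8}\lesssim\ell$. The embedding $W^{1,8}\subset L^\infty$ is uniform on these discs. Together with $\partial_t=t^{-1}(S-r\partial_r)$, it gives
$$|\partial u|_n\lesssim\ell\qquad\text{for }r\le c_1t/2.\tag{5.1}$$
This proves (2.2) outside $\mathcal X$.

### 5.2 The exterior

Work in $\mathcal X\cap\mathcal Z_j$, and write $w=\mathcal O(\psi)$ for $[w]_{n+1}\lesssim\psi$. Put $\phi=\partial_ru^j$ and $z=\partial_ru^i$. By (4.3) and Lemma 6,
$$\nabla u=\phi E_j+zE_i+\mathcal O(\ell),$$
$$\Big(c_j^2-\frac{r^2}{t^2}\Big)\phi+Q:E_j=\mathcal O(\ell),\qquad\Big(c_i^2-\frac{r^2}{t^2}\Big)z+Q:E_i=\mathcal O(\ell).\tag{5.2}$$
Let $m_0=\varepsilon t^{-1/2+\sigma}$ and $m=m_0\min(1,t^{1/4}/\langle\rho\rangle)$. We will repeatedly use
$$m_0^3\lesssim\ell\lesssim m,\qquad\langle\rho\rangle m\le t\ell .$$

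**Sizes.** By (4.3), (4.5) and the Sobolev inequality on the circle, $\partial u=\mathcal O(m_0)$. The second relation in (5.2) then gives $z=\mathcal O(\ell+m_0^2)$. Since $\alpha_j=0$, it follows that $Q:E_j=\mathcal O(m_0\ell+m_0^3)=\mathcal O(\ell)$.

The first relation in (5.2) now gives $\rho\phi=\mathcal O(t\ell)$. Each $Z\rho$ is either $\rho$ or a constant, so induction on the number of derivatives gives $|\rho|[\phi]_{n+1}\lesssim t\ell$. Using the second relation once more, we conclude that
$$\phi=\mathcal O(m),\qquad z=\mathcal O(\ell+m^2).\tag{5.3}$$

**The effective cubic term.** Taylor expansion gives $Q:E_i=\frac12\beta_j\phi^2+\mathcal O(\ell)$. Also $(c_j^2-r^2/t^2)z=\mathcal O(\ell)$. So (5.2) implies
$$z=-\frac{\beta_j\phi^2}{2(c_i^2-c_j^2)}+\mathcal O(\ell).$$
Therefore
$$Q:E_j=\beta_j\phi z+\tfrac16\gamma_j\phi^3+\mathcal O(m\ell+m^4)=\tfrac16\kappa_j\phi^3+\mathcal O(m\ell).\tag{5.4}$$

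**The transport equation.** We have $L_ju^j=t^{-1}(Su^j-\rho\phi)=\mathcal O(\ell)$, and $m\approx\ell$ where $\chi_j\ne1$. Hence
$$V_j=r^{1/2}\phi+\mathcal O(t^{1/2}\ell).\tag{5.5}$$
In the next three displays one derivative has been used, so $\mathcal O$ refers to $[\cdot]_n$. By (4.1), (5.3) and (5.4),
$$(\partial_t^2-c_j^2\partial_r^2)(r^{1/2}u^j)=\tfrac12\kappa_jr^{1/2}\phi^2\phi_r+\mathcal O\big(t^{1/2}\ell(m+t^{-1})\big).$$
Inserting the cutoff produces errors of the same size. With (5.5) we get
$$L_jV_j=-\frac{\kappa_j}{4c_jr}V_j^2\partial_rV_j+\mathcal O\big(t^{1/2}\ell(m+t^{-1})\big).$$
Replacing $1/r$ by $1/(c_jt)$ costs
$$\mathcal O(\langle\rho\rangle t^{-1/2}m^3)=\mathcal O(t^{1/2}\ell m^2).$$

Finally,
$$t^{1/2}\ell=\varepsilon t^{-0.74},\qquad\langle\rho\rangle^\nu m\le\varepsilon t^{-0.34},\qquad\langle\rho\rangle^\nu t^{-1}\lesssim t^{-0.4}.$$
This proves (2.1).

By (5.3), (5.5) and $\partial_t=t^{-1}(S-r\partial_r)$,
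$$t^{1/2}|\partial u|_k\lesssim[V_j]_k+t^{1/2}(\ell+m^2),$$
which gives (2.2). Lemma 6 and (5.1) give $|\mathcal Gu|_k\lesssim|Q|_k+\ell$ everywhere. Together with (3.2) and (2.2), this proves (2.3). Proposition 3 is proved. ∎

## 6. Existence

### 6.1 The linear solution

For $u^{\rm lin}$ we have $Q=0$, and (4.3) follows from conservation of energy and the proofs of (4.4) and (4.6). Section 5 therefore applies without (H), with $\varepsilon=1$ and $b_j=0$.

Each commutator $[L_j,Z]$ is $0$ or $L_j$. Integrating (2.1) along the lines $\rho_j=\text{const}$ shows that $\langle\rho_j\rangle^\nu[V_j^{\rm lin}]_n$ is bounded. It also shows that $V_j^{\rm lin}$ has a limit $F_j$, with
$$|V_j^{\rm lin}-F_j|+|\partial_rV_j^{\rm lin}-\partial_\rho F_j|\lesssim t^{-1/20}\langle\rho_j\rangle^{-\nu},\qquad|F_j|+|\partial_\rho F_j|\lesssim\langle\rho_j\rangle^{-\nu}.\tag{6.1}$$
By (5.5), this is the function $F_j$ of the introduction. We record two consequences.

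* If $(f,g)\neq0$, then $F_1$ and $F_2$ do not both vanish. Otherwise (6.1) and (2.2) would force the conserved energy to tend to zero.
* If $\kappa_jF_j\not\equiv0$ for some $j$, then $H>0$. Indeed $F_j^2\to0$ as $|\rho|\to\infty$, so $\partial_\rho(F_j^2)$ takes both signs along every ray on which $F_j\not\equiv0$.

### 6.2 Proof of Theorem 2(a)

Take $M=1$. Hypothesis (H) holds near $t=1$ for small $\varepsilon$. As long as it holds, integrating (2.1) with $b_j=0$ gives $B_n\le C\varepsilon$, and then (2.3) gives $A_n\le C\varepsilon$. This strictly improves all three parts of (H). By continuity, the solution is global and satisfies $A_n\le C\varepsilon$. ∎

### 6.3 Characteristics

Fix $s_1>0$, $0<\vartheta\le1/(8s_1)$ and $\Lambda\ge1$. We will choose $t_1$ and $M$ large, and then $\varepsilon$ small. From now on constants may depend on $s_1$, but not on $\vartheta,\Lambda,t_1,M,\varepsilon$.

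Put $s=\varepsilon^2\log(t/t_1)$. For fixed $j$ and $\theta$, drop the index $j$ and define characteristics $\rho_j=\rho(t,\xi)$ by
$$\dot\rho=bV^2/t,\qquad\rho(t_1,\xi)=\xi .$$
A dot denotes the $t$-derivative along these curves. Let $\mu=\partial_\xi\rho>0$. Let $\mu_*(t)\le1$ be the minimum of $\mu$ over $j,\xi,\theta$, and put $\mu_*=1$ for $t\le t_1$.

**Proposition 8.** *For suitable $t_1,M$ and all small $\varepsilon$, there is $T_1\in(t_1,T_\varepsilon)$ with $s(T_1)\le s_1$ such that*
$$s(T_1)=s_1\qquad\text{or}\qquad\mu_*(T_1)=\varepsilon^2/\Lambda .$$
*On $[1,T_1]$, (H) holds and $A_0\lesssim\varepsilon$. On $[t_1,T_1]$,*
$$|V|\lesssim\varepsilon\langle\rho\rangle^{-\nu},\qquad|\mu V_r|\lesssim\varepsilon,\qquad\Big|\frac{d\mu}{ds}-b\,\partial_\rho(F^2)(\xi,\theta)\Big|\le\vartheta.\tag{6.2}$$

*Proof.* On $[1,t_1]$, convergence to $u^{\rm lin}$ and Section 6.1 give (H) and $B_n\lesssim\varepsilon$ for small $\varepsilon$. Suppose that (H), $s\le s_1$ and $\mu_*\ge\varepsilon^2/\Lambda$ hold on $[1,T]$. By continuity, it suffices to prove the stated bounds on $[1,T]$ and to improve (H) strictly.

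**The Jacobian.** By (2.1), $\dot V=\mathcal R$. So $|V|\lesssim\varepsilon$ and $|\rho-\xi|\lesssim1$, and then $|V|\lesssim\varepsilon\langle\xi\rangle^{-\nu}$. Put $P=\mu V_r/\varepsilon$. Differentiating (2.1) and the characteristic equation gives
$$\dot P=\varepsilon^{-1}\mu\,\partial_r\mathcal R,\qquad\frac{d\mu}{ds}=2b\,\frac V\varepsilon\,P.\tag{6.3}$$
Thus $\sup|P|\le C+Ct_1^{-1/20}\sup\mu$ and $\sup\mu\le1+C\sup|P|$. For large $t_1$, both $\mu$ and $P$ are therefore bounded.

By (6.1), $V/\varepsilon-F(\xi,\theta)$ and $P-\partial_\rho F(\xi,\theta)$ are $O(t_1^{-1/20})+o(1)$ as $\varepsilon\to0$, uniformly. This proves (6.2).

Suppose $\mu\le\frac12$ somewhere on a characteristic. Then $d\mu/ds\le-1/(2s_1)$ at some point of it. By (6.2),
$$\frac{d\mu}{ds}\le-\frac1{4s_1}\quad\text{along that whole characteristic}.\tag{6.4}$$
So on every characteristic, for $s'\le s$,
$$\mu(s')\ge\min\Big\{\frac12,\ \mu(s)+\frac{s-s'}{4s_1}\Big\}.\tag{6.5}$$

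**Derivatives.** Apply $Z$ to (2.1), using $S+1$ when $Z=S$. The term $2bt^{-1}VV_r\,ZV$ is removed by the integrating factor $\mu$, and we find
$$\Big|\frac d{dt}(\mu ZV)\Big|\lesssim t^{-1}V^2|\mu V_r|+[\mathcal R]_1 .$$
Hence $[V]_1\lesssim\varepsilon\mu^{-1}\langle\xi\rangle^{-\nu}$.

For $2\le k\le n$ and $|a|\le k$, the Leibniz rule gives
$$\Big|\frac d{dt}Z^aV\Big|\lesssim t^{-1}\big(|V|[V]_1[V]_k+[V]_{k-1}^3\big)+[\mathcal R]_k .$$
By (6.5), $\mu(s')\gtrsim\mu(s)$ for $s'\le s$, and $\int_0^s\mu^{-1}ds'\lesssim1+|\log\mu(s)|$. Gronwall's inequality and induction on $k$ give $[V]_n\lesssim\varepsilon\mu^{-C}\langle\xi\rangle^{-\nu}$. So by (2.3),
$$A_0\lesssim\varepsilon,\qquad A_1\lesssim\varepsilon\mu_*^{-1},\qquad A_n\lesssim\varepsilon\mu_*^{-C}.\tag{6.6}$$

**Improving (H).** Since $|d\mu/ds|\le C$, there is a constant $s_0>0$ such that $\mu_*\ge\frac12$ for $s\le s_0$. In that range, (6.6) improves (H) at once.

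For $s\ge s_0$ we have $\log t\ge s_0\varepsilon^{-2}$. Therefore
$$A_n\le C\varepsilon(\Lambda\varepsilon^{-2})^C\le\tfrac12\eta t^\delta$$
for small $\varepsilon$. Inequality (6.5) also holds for $\mu_*$, and $dt/t=\varepsilon^{-2}ds$. Thus
$$\int_1^t\Big(A_1+\frac{A_1^2}M\Big)\frac{d\tau}\tau\le C\varepsilon\log t_1+\frac C\varepsilon\log\frac\Lambda{\varepsilon^2}+\frac{C\Lambda}{M\varepsilon^2}.$$
Take $M\ge4C\Lambda/(\delta s_0)$ and then $\varepsilon$ small. The right side is then at most $\frac12\delta\log t$. This choice is not circular, because $C$ and $s_0$ do not depend on $M$. ∎

### 6.4 Proof of Theorem 2(b)

Let $s_1<1/H$, and choose $\vartheta$ with $s_1(H+\vartheta)<1$. By (6.2), $\mu_*\ge1-s_1(H+\vartheta)>0$. For small $\varepsilon$, Proposition 8 with $\Lambda=1$ therefore gives $s(T_1)=s_1$. Hence $\varepsilon^2\log T_\varepsilon\ge s_1$. ∎

## 7. Blow-up

In this section $W$ is isotropic.

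### 7.1 Proof of Theorem 2(c)

Fix $s_1>1/H$ and $\vartheta$ with $s_1(H-\vartheta)>1$. The constant $\Lambda$ will be chosen at the end. On a characteristic where the maximum defining $H$ is attained, (6.2) gives $\mu\le1-s(H-\vartheta)$. So the second alternative in Proposition 8 holds, and $T_1\ge e^{s_0/\varepsilon^2}$.

Choose $j$ and a point at time $T_1$ where $\mu=\varepsilon^2/\Lambda$. By (6.2)–(6.4), at this point
$$|V_j|\approx\varepsilon,\qquad|\rho_j|\lesssim1,\qquad-b_jV_j\partial_rV_j\ge\frac\Lambda{8s_1}.\tag{7.1}$$
We show that $T_\varepsilon\le2T_1$ if $\Lambda$ is large. This gives $\limsup\varepsilon^2\log T_\varepsilon\le s_1$, which together with (b) proves (c).

**A one-dimensional system.** By uniqueness, the polar components $u^1,u^2$ depend only on $(t,r)$. The vector $\mathbf U=(u^1_t,u^2_t,u^1_r,u^2_r,u^1/r,u^2/r)$ satisfies
$$\mathbf U_t+\mathbf A(\mathbf U)\mathbf U_r=\frac{\mathbf s(\mathbf U)}r,\qquad\mathbf A=\begin{pmatrix}0&-\mathbf C&0\\-I&0&0\\0&0&0\end{pmatrix}.\tag{7.2}$$
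Here $\mathbf C_{kl}=W''(\nabla u)[E_k,E_l]$, and $\mathbf s$ is smooth with $\mathbf s(0)=0$.

Near $\mathbf U=0$ the eigenvalues $\lambda_1,\dots,\lambda_6$ of $\mathbf A$ are close to $c_1,c_2,-c_1,-c_2,0,0$. There is a smooth basis of right eigenvectors $\mathbf r_k$, with dual basis $\mathbf l_k$. Normalize the $u^j_r$-component of $\mathbf r_j$ to be $1$. Put
$$U_k=\mathbf l_k(0)\mathbf U,\qquad w_k=\mathbf l_k(\mathbf U)\mathbf U_r .$$

On the integral curve of $\mathbf r_j$ through $0$ we have $\nabla u=\phi E_j+z(\phi)E_i$. The vector with $j$-component $1$ and $i$-component $z'$ is an eigenvector of $\mathbf C$ with eigenvalue $\lambda_j^2$. Hence
$$z'=-\frac{\beta_j\phi}{c_i^2-c_j^2}+O(\phi^2),$$
$$\lambda_j^2=c_j^2+\beta_jz+\tfrac12\gamma_j\phi^2+\beta_j\phi z'+O(\phi^3)=c_j^2+\tfrac12\kappa_j\phi^2+O(\phi^3).$$
It follows that, for all small $\mathbf U$,
$$\nabla\lambda_j\cdot\mathbf r_j=\frac{\kappa_j}{2c_j}U_j+O\Big(\sum_{k\ne j}|U_k|+|\mathbf U|^2\Big).\tag{7.3}$$

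From (7.2),
$$(\partial_t+\lambda_k\partial_r)\mathbf U=\sum_l(\lambda_k-\lambda_l)w_l\mathbf r_l+\mathbf s/r.\tag{7.4}$$
Differentiate (7.2) in $r$, substitute $\mathbf U_r=\sum w_k\mathbf r_k$, and use (7.4). This gives John's identity
$$\partial_tw_k+\partial_r(\lambda_kw_k)=O\Big(\sum_{l\ne l'}|w_lw_{l'}|+\frac{|w|}r+\frac{|\mathbf U|}{r^2}\Big).\tag{7.5}$$

**The state at time $T_1$.** Divide $t$ and $r$ by $T_1$, keeping the values of $\mathbf U$. The system (7.2) is unchanged, and $w_k$ now refers to the new variables. Fix $d>0$ such that $\chi_j=1$ on $I=[c_j-d,c_j+d]$, and put $\mathsf a=\varepsilon T_1^{-1/2}$. On $\{1\}\times I$, as $\varepsilon\to0$,
$$|\mathbf U|\lesssim\mathsf a,\qquad U_k=o(\mathsf a)\ \text{ and }\ w_k=o(1)\ \ (k\ne j),\qquad\int_I|w_j|\,dr=o(1).\tag{7.6}$$

The first two bounds follow from $A_0\lesssim\varepsilon$ and $\mathbf U-u^j_r\,\mathbf r_j(0)=O(|\mathcal G_ju|)$. For the third, use
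$$S\mathbf U=\sum_k(r-t\lambda_k)w_k\mathbf r_k+t\,\mathbf s/r .$$
Here $|S\mathbf U|\lesssim T_1^{\delta-1/2}$ by (H), and $|r-\lambda_k|\gtrsim1$ on $I$ for $k\ne j$. The last integral in (7.6) is invariant under scaling, and by (H) it is $O(T_1^{\delta-1/2}T_1^{1-\nu})=o(1)$.

The point in (7.1) is now $r_*=c_j+o(1)$. Let $\phi_*$ be the value of the component $u_r^j$ of $\mathbf U$ there, and put $k_*=\kappa_j\phi_*/(4c_j)$. By (5.5), (7.1) and (7.6), for small $\varepsilon$,
$$|\phi_*|\approx\mathsf a,\qquad-k_*w_j(1,r_*)=-(1+o(1))\,b_jV_j\partial_rV_j\ge\frac\Lambda{16s_1}.\tag{7.7}$$

**The last time interval.** Let $\tau\le\min(1,d/(8c_2))$ be small and independent of $\Lambda$. Suppose that the solution is smooth up to the rescaled time $1+\tau$. Consider the trapezoid
$$1\le t\le1+\tau,\qquad|r-c_j|\le d-2c_2(t-1).$$
Assume that in it, up to some time, $\mathbf U$ lies in a fixed small neighbourhood of $0$ and $|w_k|\le1$ for $k\ne j$. Then backward characteristics stay in the trapezoid. By (7.5),
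$$\partial_t|w_j|+\partial_r(\lambda_j|w_j|)\le C(1+|w_j|).$$
Integration and Gronwall's inequality give $\int|w_j|\,dr\le C\tau$ on each time slice, for small $\varepsilon$.

Let $\mathcal C$ be a $k$-characteristic with $k\ne j$. Integrate the same inequality over the part of the trapezoid to the left of $\mathcal C$ if $\lambda_j>\lambda_k$, and to the right otherwise. Since $|\lambda_j-\lambda_k|\gtrsim1$, we get $\int_{\mathcal C}|w_j|\,dt\le C\tau$. Along $\mathcal C$, (7.5) gives $|dw_k/dt|\le C(1+|w_j|)$. Therefore $|w_k|\le C\tau$.

For every $k$, including $j$, we have $\mathbf l_k(0)\mathbf r_l(\mathbf U)=O(|\mathbf U|)$ when $l\ne k$. So (7.4) gives
$$|(\partial_t+\lambda_k\partial_r)U_k|\le C|\mathbf U|\Big(1+\sum_{l\ne k}|w_l|\Big).$$
Each $U_k$ thus changes by at most $C\tau\sup|\mathbf U|$ along its own characteristics. For small $\tau$ this gives $|\mathbf U|\lesssim\mathsf a$. Both assumptions are improved, so they hold on the whole trapezoid.

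The $j$-characteristic from $(1,r_*)$ stays in the trapezoid. Along it, $U_j=\phi_*+O(\tau\mathsf a)$ and $U_k=O(\tau\mathsf a)$ for $k\ne j$. By (7.3), $(\nabla\lambda_j\cdot\mathbf r_j)/k_*\ge1$ there if $\tau$ is small. By (7.5) and (7.7), the function $y=-k_*w_j$ satisfies
$$\frac{dy}{dt}\ge y^2-C(1+|y|),\qquad y(1)\ge\frac\Lambda{16s_1}.$$
Neither $C$ nor $\tau$ depends on $\Lambda$. For large $\Lambda$, $y$ becomes infinite before time $1+\tau$, which contradicts smoothness. Hence $T_\varepsilon\le2T_1$. ∎

### 7.2 Failure of the quadratic null condition

The following is the classical argument of John and Hörmander, included for completeness.

**Lemma 9.** *If $\alpha_2\ne0$, there are radial data for which $T_\varepsilon\lesssim\varepsilon^{-2}$.*

*Proof.* Take nonzero data parallel to $\omega$ that commute with rotations. By reflection symmetry, $u=\psi(t,r)\omega$ and $F_1=0$. By Section 6.1, $F_2\not\equiv0$. After changing the sign of the data if necessary, $\alpha_2F_2(\xi)>0$ for some $\xi<r_0$.

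Put $c=c_2$ and $\mathbf U=(\psi_t,\psi_r,\psi/r)$. The equation is
$$\psi_{tt}=\lambda^2\psi_{rr}+\frac{c^2(\psi_r-\psi/r)+O(|\mathbf U|^2)}r,$$
where
$$\lambda=\lambda(\psi_r,\psi/r)=c+\frac{\alpha_2}{2c}\psi_r+O\big(|\psi/r|+\psi_r^2\big).$$
The functions $R^\pm=\int_0^{\psi_r}\lambda(p,\psi/r)\,dp\mp\psi_t$ satisfy
$$(\partial_t\pm\lambda\partial_r)R^\pm=\mp\frac c{2r}(R^++R^-)+\frac{O(|\psi/r|+|\mathbf U|^2)}r.\tag{7.8}$$

Fix a large $t_1$. Consider the strip between the outgoing characteristic from $(t_1,ct_1+\xi)$ and the front $r=ct+r_0$. The front is also an outgoing characteristic, so the two curves cannot meet while the solution is smooth.

Assume that in the strip, up to some time, $|\mathbf U|\le C_1\varepsilon t^{-1/2}$ and $r-ct\ge\xi-1$. The constants below may depend on $C_1$, but not on $t_1$. Integrating from the front gives $|\psi/r|\lesssim\varepsilon t^{-3/2}$.

A backward incoming characteristic reaches the front or the line $t=t_1$ in time $O(1)$. On the front $R^-=0$. On $t=t_1$ we have $|R^-|\lesssim\varepsilon/t_1$ for small $\varepsilon$, by (2.3) for $u^{\rm lin}$. So (7.8) gives $|R^-|\lesssim\varepsilon/t$ in the strip, and then
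$$(\partial_t+\lambda\partial_r)(t^{1/2}R^+)=O(\varepsilon t^{-3/2}).$$
Thus $t^{1/2}\psi_r$ changes by $O(\varepsilon t_1^{-1/2})$ along each outgoing characteristic, and $\psi_t=-c\psi_r+O(\varepsilon/t)$.

Choose $C_1$ large in terms of $\sup|F_2|$, then $t_1$ large, then $\varepsilon$ small. The bound on $\mathbf U$ is improved. On the inner boundary, $(ct)^{1/2}\psi_r/\varepsilon$ stays close to $F_2(\xi)$, so $\lambda-c\gtrsim\varepsilon t^{-1/2}$ there. This improves the second assumption. It also forces the inner boundary to meet the front by time $O(\varepsilon^{-2})$. ∎

### 7.3 Proof of Theorem 1

Since $\alpha_1=0$ for isotropic $W$, condition 2 implies condition 1 by Theorem 2(a).

If $\alpha_2\ne0$, condition 1 fails by Lemma 9. Suppose instead that $\alpha_2=0$ and $\kappa_j\ne0$ for some $j$. Take $f=\psi(r)e_j$ and $g=0$, with $0\ne\psi\in C_c^\infty(0,\infty)$. The linear solution remains parallel to $e_j$, so $F_i=0$. By Section 6.1, $F_j\not\equiv0$ and $H>0$. Theorem 2(c) then gives $T_\varepsilon<\infty$ for all small $\varepsilon$. ∎

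## References

[Ag] R. Agemi, Global existence of nonlinear elastic waves, *Invent. Math.* 142 (2000), 225–250.

[Al] S. Alinhac, The null condition for quasilinear wave equations in two space dimensions, I, *Invent. Math.* 145 (2001), 597–618; II, *Amer. J. Math.* 123 (2001), 1071–1101.

[C] D. Christodoulou, *The Formation of Shocks in 3-Dimensional Fluids*, EMS, 2007.

[H1] A. Hoshiga, The existence of global solutions to systems of quasilinear wave equations with quadratic nonlinearities in 2-dimensional space, *Funkcial. Ekvac.* 49 (2006), 357–384.

[H2] A. Hoshiga, Lower bound of the lifespan of the solution to systems of quasi-linear wave equations with multiple propagation speeds, arXiv preprint, June 2017.

[HKM] T. J. R. Hughes, T. Kato and J. E. Marsden, Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity, *Arch. Rational Mech. Anal.* 63 (1977), 273–294.

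[Hö] L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997.

[J1] F. John, Formation of singularities in one-dimensional nonlinear wave propagation, *Comm. Pure Appl. Math.* 27 (1974), 377–405.

[J2] F. John, Formation of singularities in elastic waves, *Lecture Notes in Physics* 195, Springer, 1984, 194–210.

[J3] F. John, *Nonlinear Wave Equations, Formation of Singularities*, AMS, 1990.

[KS] S. Klainerman and T. C. Sideris, On almost global existence for nonrelativistic wave equations in 3D, *Comm. Pure Appl. Math.* 49 (1996), 307–321.

[KuS] A. G. Kulikovskii and E. I. Sveshnikova, *Nonlinear Waves in Elastic Media*, CRC Press, 1995.

[L] Z. Lei, Global well-posedness of incompressible elastodynamics in two dimensions, *Comm. Pure Appl. Math.* 69 (2016); arXiv:1402.6605.

[S] T. C. Sideris, Nonresonance and global existence of prestressed nonlinear elastic waves, *Ann. of Math.* 151 (2000), 849–874.

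[W] X. Wang, Global existence for the 2D incompressible isotropic elastodynamics for small initial data, arXiv:1407.0453.

[Z1] D. Zha, Remarks on nonlinear elastic waves in the radial symmetry in 2-D, arXiv:1512.01373.

[Z2] D. Zha, Scattering and rigidity for nonlinear elastic waves, arXiv:2212.05405.
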